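# Divergence of renormalized perturbation theory for the $\varphi^4$ interaction in four dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

Time ordered products define interacting fields as formal power series, up to finite renormalizations which may be chosen freely at every order. We show that for the $\varphi^4$ interaction in four dimensions no such choice makes perturbation theory converge. On every compact homogeneous Riemannian four-manifold, in particular on tori and on the sphere, the theory with constant coupling diverges factorially for all masses outside a set of zero capacity. For suitable prescriptions we also prove the matching upper bound, so that the Borel transforms of the Schwinger functions have a finite, nonzero radius of convergence. In infinite volume, the loop expansion of the effective potential diverges factorially for almost every value of the mass and of the field, in every mass independent scheme. On an arbitrary globally hyperbolic spacetime, the expectation value of the $S$-matrix diverges in almost every member of a one-parameter family of Hadamard states. The proofs continue the coefficients analytically in a parameter, to a point where renormalization cannot produce cancellations.

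## Introduction

### Formal series in quantum field theory: state of the art

Perturbative interacting fields on globally hyperbolic spacetimes were constructed in [2, 3]. The regularity assumptions were weakened for Wick powers in [4] and for time ordered products in Moro's thesis [1], which is our starting point. Ultraviolet and infrared problems are under control in this framework, but the result is a formal series.

The classification of time ordered products [1, Chapter 4] leaves finitely many constants free at each order and places no restriction on their growth. It is therefore natural to ask whether some choice turns the formal theory into a convergent one. Convergence is known for the sine-Gordon model [5]. For polynomial interactions it is expected to fail, and this expectation is one motivation for the non-perturbative approaches of [6, 7].

### Large orders of the $\varphi^4$ model: state of the art

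The expectation goes back to Dyson [8]. The cubic interaction was studied by Hurst, Thirring and Petermann [9]. Divergence was proved in two dimensions by Jaffe [10], and for $\varphi^4$ in three dimensions by de Calan and Rivasseau [11]. These models are superrenormalizable, and the proofs rest on the signs of Feynman amplitudes.

In four dimensions counterterms occur at all orders and renormalized amplitudes have no definite sign. Singularities of the Borel transform are predicted by the arguments of Lipatov and 't Hooft [12]. The rigorous results for the one-component model are upper bounds of order $C^nn!$ [13, 14, 15]; see [16] for an account. We know of no earlier proof that this model diverges at constant coupling, in finite or infinite volume.

### Structure of the paper and main results

We say that $\sum a_n\lambda^n$ is *Gevrey* if $|a_n|\le C^nn!$ for $n\geq1$, and that it *diverges factorially* if
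$$\limsup_{n\to\infty}\,(|a_n|/n!)^{1/n}>0 .$$
The two properties together say that the Borel transform has a finite, nonzero radius of convergence.

**Section 1: Preliminaries.** We collect three lemmas on formal series and on the propagation of smallness.

**Section 2: The $S$-matrix.** Theorem 2.1 proves divergence on every globally hyperbolic spacetime, for every time ordered product. It shows the method in its simplest form.

**Section 3: Schwinger functions.** The main result is Theorem 3.7. On a compact homogeneous four-manifold, in every renormalization prescription, some two- or four-point function diverges factorially for all masses outside a polar set. There are prescriptions in which all Schwinger functions are Gevrey. In those, every connected even-point function diverges factorially outside a polar set, provided its test functions have nonzero mean. The examples $T^4$, $S^1\times S^3$ and $S^4$ are the Euclidean versions of a thermal state in a periodic box, a thermal state of the Einstein universe, and the de Sitter invariant state [18].

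**Section 4: The effective potential.** Theorem 4.3 proves factorial divergence on $\mathbb R^4$, for almost every mass and constant field, in every mass independent scheme.

We do not show that the exceptional sets are empty, and we do not locate the Borel singularities. In particular, the divergence of a single Schwinger function on $\mathbb R^4$ at exactly zero field remains open.

Several ingredients are borrowed. Potential theory has long been used to study convergence sets of formal series [19]. The dominance of the constant mode at small mass is familiar from finite size scaling [20]. Our upper bound uses Polchinski's equation [21], a Hamilton–Jacobi majorant as in [22], and norms and localization operators in the spirit of [23]. Renormalizability on Riemannian manifolds was proved with flow equations in [17].

## 1. Preliminaries

### 1.1 Gevrey maps

Let $F=\sum_{n\ge1}F_n$ be a formal map between finite dimensional normed spaces, with $F_n$ symmetric and $n$-linear. A family of such maps is *uniformly Gevrey* if $\|F_n\|\le C^nn!$ with a common $C$. By polarization it suffices to check this on the diagonal.

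**Lemma 1.1.** *Compositions of uniformly Gevrey families are uniformly Gevrey. So are the formal inverses of such a family, provided $\|F_1^{-1}\|$ is bounded.*

*Proof.* Set $F^\sharp(t)=\sum\|F_n\|t^n/(n-1)!$, a convergent series. Since
$$(m-1)!\,(n_1-1)!\cdots(n_m-1)!\le(n_1+\dots+n_m-1)!,$$
the series $(F\circ G)^\sharp$ is dominated coefficientwise by $F^\sharp\circ G^\sharp$.

For the inverse $G$ we may assume $F=\mathrm{id}+R$, with $R$ of order at least two. Then $G=\mathrm{id}-R\circ G$. By induction $G^\sharp$ is dominated by the analytic solution of $g=t+R^\sharp(g)$, $g(0)=0$. ∎

### 1.2 Propagation of smallness

**Lemma 1.2.** *Let $P_n$ be polynomials on $\mathbb R^q$ of degree $O(n)$. If $|P_n|^{1/n}\to0$ pointwise on a set of positive measure, then $\|P_n\|^{1/n}\to0$, where $\|P\|$ is the largest modulus of a coefficient.*

*Proof.* By Egorov's theorem the convergence is uniform on a set $E$ of positive measure contained in a cube $K$. The Remez inequality [24] gives $\sup_K|P|\le C^{\deg P}\sup_E|P|$ for real polynomials, with $C=C(E,K)$. We apply it to real and imaginary parts, and use $\|P\|\le C_K^{1+\deg P}\sup_K|P|$. ∎

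A Borel subset of $\mathbb C$ is *polar* if it has zero logarithmic capacity. Polar sets have Hausdorff dimension zero. A non-polar Borel set carries a compactly supported probability measure $\mu$ with $\inf_a\int\log|z-a|\,d\mu(z)>-\infty$ [25].

**Lemma 1.3.** *Let $F_n$ be entire functions such that $|F_n|\le C_R^n$ on $|z|\le R$ for each $R$, and $|F_n(0)|\ge c^n>0$ for large $n$. Then $\{z:|F_n(z)|^{1/n}\to0\}$ is polar.*

*Proof.* Otherwise this set carries a measure $\mu$ as above, supported in some disc $|z|\le R$. By Jensen's formula, $F_n$ has $O(n)$ zeros $a_i$ in $|z|<2R$. Divide $F_n$ by their Blaschke product in that disc. The quotient has no zeros, is bounded by $C_{2R}^n$, and has modulus at least $c^n$ at the origin. Harnack's inequality then gives
$$\log|F_n(z)|\ge\sum_i\log|z-a_i|-O(n),\qquad |z|\le R .$$
Thus $n^{-1}\int\log|F_n|\,d\mu$ is bounded below. By Fatou's lemma it tends to $-\infty$, a contradiction. ∎

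## 2. Large orders in quantum field theory: the $S$-matrix

In this section the parameter is the state, and the coefficients depend on it polynomially. We use the functional formalism of [1, Chapters 3 and 4], with $\hbar=1$, on a globally hyperbolic spacetime $(M,g)$.

Let $\omega$ be a quasifree Hadamard state whose two-point function has symmetric part $H$. An algebra element $A$ is represented by a functional $\alpha_H(A)$, and $\omega(A)=\alpha_H(A)(0)$.

Let $u$ be a real smooth solution of the Klein–Gordon equation. Adding $t\,u\otimes u$ to the two-point function, with $t\ge0$, gives another quasifree Hadamard state $\omega_t$. If $\partial_u$ is the functional derivative along $u$, then for polynomial $A$
$$\omega_t(A)=\big(e^{t\partial_u^2/2}\alpha_H(A)\big)(0).\tag{2.1}$$

**Theorem 2.1.** *Let $\{T_n\}$ be any time ordered product in the sense of [1]. Let $V=\Phi^k(f)$ be a Wick power with $k\ge3$ and $c=\int fu^kd\mu_g\ne0$. For almost every $t>0$, the coefficients*
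$$a_n(t)=\frac{i^n}{n!}\,\omega_t\big(T_n(V,\dots,V)\big)$$
*of $\omega_t(S(\lambda V))$ satisfy $\limsup_n\big(|a_n(t)|/(n!)^{k/2-1}\big)^{1/n}>0$.*

*Proof.* We have $\partial_u^kV=k!\,c\,1$. Constants have empty support, so causal factorization gives $T_n(1,\dots,1)=1$. Field independence then yields
$$\partial_u^{kn}T_n(V,\dots,V)=(kn)!\,c^n\,1,$$
and higher derivatives vanish. By (2.1), $a_n$ is a polynomial of degree at most $kn/2$. For even $n$ its leading coefficient has modulus $(kn-1)!!\,|c|^n/n!$, which is at least $c_1^n(n!)^{k/2-1}$ with $c_1>0$. Apply Lemma 1.2 to $a_n/(n!)^{k/2-1}$. ∎

## 3. Large orders in quantum field theory: Schwinger functions

We now take a constant coupling and the distinguished Euclidean state. The parameter is the mass. The dependence on it is no longer polynomial, so we need an upper bound valid for all complex masses. Most of this section is devoted to that bound.

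### 3.1 Renormalization prescriptions

Let $X$ be a compact connected Riemannian four-manifold whose isometry group $G$ acts transitively. Let $\Delta\ge0$ be its Laplacian and $\Omega=\mathbb C\setminus(-\operatorname{spec}\Delta)$. The scalar curvature is constant, and we write $z=m^2+\kappa R$. For $\ell>0$ and $z\in\Omega$ set
$$C^\ell(z)=e^{-\ell^2(\Delta+z)}(\Delta+z)^{-1}.$$

Let $\mathfrak p$ be the finite dimensional complex space of local interactions
$$\int_X\Big(g\varphi^4+Z^{ab}\partial_a\varphi\,\partial_b\varphi+(\nu_0+\nu_1z)\varphi^2\Big),\tag{3.1}$$
where $g,\nu_0,\nu_1$ are constants and $Z$ is a $G$-invariant symmetric tensor.

Given a cutoff $\varepsilon$ and a bare interaction $V^\varepsilon\in\lambda\,\mathfrak p[[\lambda]]$, we perturb the Gaussian measure of covariance $C^\varepsilon(z)$ formally by $e^{-V^\varepsilon}$. Its connected Schwinger functions are
$$S^\varepsilon_k(f;z)=\sum_n\lambda^nS^\varepsilon_{k,n}(f;z),\qquad f=(f_1,\dots,f_k)\in C^\infty(X)^k .$$
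Each coefficient is a finite sum of Feynman graphs and is holomorphic in $z\in\Omega$.

**Definition 3.1.** A *prescription* is a sequence $\varepsilon\to0$, together with bare interactions satisfying $g=\lambda/4!+O(\lambda^2)$, such that every $S^\varepsilon_{k,n}(f;z)$ has a limit $S_{k,n}(f;z)$ for $z>0$. It is a *Gevrey prescription* if, for two distinct values $z_1,z_2>0$, all two- and four-point functions are Gevrey.

**Remark.** The terms in (3.1) include all the field dependent counterterms allowed by local covariance and scaling [1, 3, 4]. Nothing is assumed about their growth with the order. On the sphere and the cubic torus, $Z$ is a multiple of the metric. On other spaces we also admit anisotropic $Z$.

For a smooth invariant symmetric kernel $D$, define
$$\mathcal R_DV=-\log\big(e^{\frac12\langle D,\delta^2/\delta\varphi^2\rangle}e^{-V}\big),$$
always discarding terms independent of $\varphi$. Then $\mathcal R_D\mathcal R_{D'}=\mathcal R_{D+D'}$, and $V^s=\mathcal R_{sD}V$ solves Polchinski's equation
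$$\partial_sV^s=\tfrac12\langle D,(V^s)''\rangle-\tfrac12\langle (V^s)',D(V^s)'\rangle.\tag{3.2}$$

For $\ell\geq\varepsilon$ set $V_\ell=\mathcal R_{C^\varepsilon-C^\ell}V^\varepsilon$, and set $V_\infty=\mathcal R_{C^\varepsilon}V^\varepsilon$. A Gaussian shift shows that the generating functional of the $S_k^\varepsilon$ is
$$\tfrac12\langle f,C^\varepsilon f\rangle-V_\infty(C^\varepsilon f).\tag{3.3}$$
Since $C^\varepsilon-C^\ell$ is entire in $z$, the interaction $V_\ell$ has the form
$$V=\sum_{i\ge1}\ \sum_{\substack{2\le k\le2i+2\\ k\text{ even}}}\ \sum_{p\ge0}\lambda^iz^p\,V_{i,k,p}(\varphi^{\otimes k}),\tag{3.4}$$
with invariant symmetric distributions $V_{i,k,p}$ on $X^k$. We write $V^{(k,p)}$ for the part with given $k$ and $p$.

### 3.2 Norms and localization

Below, $c$ denotes constants depending only on $X$. For $0<\ell\le1$ and $y\in X^k$ put $w_\ell(y)=(1+\operatorname{diam}(y)/\ell)^3$. Call $F\in C^\infty(X^k)$ *$\ell$-admissible* if
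$$\ell^{|\alpha|}\,|\nabla_1^{\alpha_1}\cdots\nabla_k^{\alpha_k}F|\le w_\ell\qquad\text{whenever all }\alpha_i\le3 .$$
The norm of a tensor is its supremum on unit vectors. For invariant kernels define
$$|V|_\ell=\ell^{4-k}\sup_{F\ \ell\text{-admissible}}|V(F)|,\qquad [D]_\ell=\max_{a,b\le3}\ \sup\ \ell^{2+a+b}(1+d/\ell)^8|\nabla_1^a\nabla_2^bD|,$$
where $d$ is the distance. Averaging preserves admissibility, so for symmetric $V$ we may take $F$ invariant and symmetric.

Let $\operatorname{tr}_DV$ denote the contraction of two arguments of $V$ with $D$. Let $V\circ_DW$ denote the symmetrized contraction of one argument of $V$ with one of $W$.

**Lemma 3.2.** *With $c$ independent of the number of arguments,*
$$|\operatorname{tr}_DV|_\ell\le[D]_\ell|V|_\ell,\qquad |V\circ_DW|_\ell\le c\,[D]_\ell|V|_\ell|W|_\ell .$$

*Proof.* If $F$ is admissible, so is $\ell^2[D]_\ell^{-1}D\otimes F$. This proves the first bound.

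For the second, let $V,W$ have $k,k'$ arguments $y,y'$. We must evaluate $V\otimes W$ on $D(y_1,y_1')F$, where $F$ is an admissible function of the remaining points. Their diameter is at most $\operatorname{diam}y+d(y_1,y_1')+\operatorname{diam}y'$. The scaled derivatives of this test function are therefore bounded by
$$[D]_\ell\,\ell^{-2}\big(1+d(y_1,y_1')/\ell\big)^{-5}w_\ell(y)w_\ell(y').$$
Since $W$ is invariant, we may average over the action of $G$ on $y'$. This replaces the decaying factor by $c\ell^4$. Applying $W$ and then $V$ gives the bound $c[D]_\ell\,\ell^{k+k'-6}|V|_\ell|W|_\ell$, as required. ∎

Next we define a projection $\operatorname{Loc}$ onto interactions of the form (3.1). It does not depend on the scale.

An invariant function $F$ has a constant value $F_0$ on the diagonal. If $k=2$ and $F$ is symmetric, its first derivatives vanish there, and its Hessian is determined by the invariant symmetric tensor $h_F=\nabla_1\nabla_2F$. For each invariant symmetric tensor $h$, fix an invariant symmetric function $P_h$, linear in $h$, which vanishes on the diagonal and has $h_{P_h}=h$. To obtain one, cut off and symmetrize $-\frac12h(\exp_{y_1}^{-1}y_2,\exp_{y_1}^{-1}y_2)$.

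On invariant symmetric $F$ set
$$(\operatorname{Loc}V_{i,k,p})(F)=\begin{cases}V_{i,k,p}(F_0),&(k,p)=(4,0)\text{ or }(2,1),\\ V_{i,k,p}(F_0+P_{h_F}),&(k,p)=(2,0),\\ 0,&\text{otherwise.}\end{cases}$$
The functions $1$ and $\ell^{-2}P_h/(c|h|)$ are $\ell$-admissible. Hence $\operatorname{Loc}$ is bounded for $|\cdot|_\ell$, uniformly in $\ell$.

We now fix an order $n$ and ignore higher powers of $\lambda$. For $x\ge1$ and $\varrho>0$ put
$$\|V\|_{\ell,x,\varrho}=\sum_{i\le n}\sum_{k,p}k\varrho^{k-1}\,x^{-(i+1-k/2)}\,\ell^{-2p}\,|V_{i,k,p}|_\ell,\qquad \|V\|_{\ell,x}=\|V\|_{\ell,x,1}.$$
The exponent $i+1-k/2$ is the loop number, and it lies between $0$ and $n$.

**Lemma 3.3.** *For $L\ge2$ and $L\ell\le1$,*
$$\|(1-\operatorname{Loc})V\|_{L\ell,x}\le cL^{-1}\|V\|_{\ell,x,1/2}.$$

*Proof.* An $L\ell$-admissible function is $\ell$-admissible. The change of norm therefore multiplies the $(k,p)$ part by at most $2^{k-1}L^{4-k-2p}$. This suffices when $k+2p\ge6$.

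In the three remaining cases, $1-\operatorname{Loc}$ replaces $F$ by a function $H$ which is $L\ell$-admissible up to a factor $c$. The derivatives of $H$ of order less than $\sigma$ vanish on the diagonal, where $\sigma=3$ for $(k,p)=(2,0)$ and $\sigma=1$ otherwise. It is enough to show that
$$\ell^{|\alpha|}|\nabla^\alpha H|\le cL^{-\sigma}w_\ell .$$
This is immediate if $|\alpha|\ge\sigma$. It also holds where $\operatorname{diam}y\ge L\ell$, since there $w_{L\ell}\le8L^{-3}w_\ell$. In the remaining case, Taylor's formula along geodesics gives $|\nabla^\alpha H|\le c(\operatorname{diam}y)^{\sigma-|\alpha|}(L\ell)^{-\sigma}$, which implies the claim. ∎

**Lemma 3.4.** *There is a constant $c_0=c_0(X)$ with the following property. Suppose that $D=\sum z^pD_p$ satisfies $\sum\ell^{-2p}[D_p]_\ell\le\gamma$, and that $c_0\gamma\,(n/x+\|V\|_{\ell,x})\le1$. Then*
$$\|\mathcal R_{sD}V\|_{\ell,x,1/2}\le\|V\|_{\ell,x}\qquad(0\le s\le1).$$

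*Proof.* Up to order $n$, equation (3.2) is a finite triangular system in the indices $i,k$. Its first term raises the loop number by one, and its second term adds loop numbers.

Let $N(s,\varrho)=\|V^s\|_{\ell,x,\varrho}$. It is Lipschitz in $s$. In $\varrho$ it is a polynomial of degree at most $2n+1$ with nonnegative coefficients. Lemma 3.2 gives, for almost every $s$ and all $\varrho\ge1/2$,
$$\partial_sN\le c\gamma\big(x^{-1}\partial_\varrho^2N+2N\partial_\varrho N\big)\le c\gamma\,(4n/x+2N)\,\partial_\varrho N .$$
Thus $N(s,1-s/2)$ is nonincreasing as long as $c\gamma(4n/x+2N)<1/2$. For large $c_0$ this condition holds at $s=0$, and hence on all of $[0,1]$. ∎

### 3.3 The upper bound for complex masses

Two parts of the interaction vanish at tree level, and we give them an extra weight. For $0<\eta\le1$ set
$$q_{\ell,x}(V)=\|V\|_{\ell,x}+\eta x\Big(\|V^{(2,0)}\|_{\ell,x}+\|(1-\operatorname{Loc})V^{(4,0)}\|_{\ell,x}\Big).$$
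For a series $a=\sum a_i\lambda^i$ write $|a|_x=\sum_{i\le n}|a_i|x^{-i}$. If $\eta x\ge1$ and $\operatorname{Loc}V$ has coordinates $(g,Z,\nu_0,\nu_1)$, then
$$q_{\ell,x}(\operatorname{Loc}V)\le c\big(x|g|_x+|\nu_1|_x+\eta x|Z|_x+\eta x\ell^2|\nu_0|_x\big).\tag{3.5}$$

**Lemma 3.5.** *For each $L\ge2$ there is a constant $c_L$ with the following property. Suppose that $L\ell\le1$, $x\ge c_Ln$ and $q=q_{\ell,x}(V)\le\eta\le1/c_L$. Let $V^+=\mathcal R_{C^\ell-C^{L\ell}}V$. Then*
$$q_{L\ell,x}\big((1-\operatorname{Loc})V^+\big)\le cq/L,\tag{3.6}$$
*with $c$ independent of $L$. The coordinates of $\operatorname{Loc}(V^+-V)$ satisfy*
$$x|\delta g|_x+|\delta\nu_1|_x+\eta x|\delta Z|_x+\ell^2|\delta\nu_0|_x\le c_L\,q/x.\tag{3.7}$$

*Proof.* We write $\lesssim$ for bounds whose constants depend only on $X$ and $L$. The covariance is
$$D=\int_{\ell^2}^{L^2\ell^2}e^{-\tau(\Delta+z)}d\tau .$$
Gaussian bounds for the derivatives of the heat kernel give $\sum\ell^{-2p}[D_p]_\ell\lesssim1$. Hence Lemma 3.4 applies, and the parts of $V^s$ with at most six legs have norm $\lesssim q$.

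Let $U_k^s=(V^s)^{(k,0)}$. By (3.2),
$$\|\partial_sU_2^s\|\lesssim q/x+q\|U_2^s\|,\qquad \|U_2^0\|\le q/(\eta x).$$
Gronwall's inequality yields
$$\|U_2^s\|\lesssim q/(\eta x)\le1/x.\tag{3.8}$$

Consider (3.2) for the parts $(2,0)$, $(4,0)$ and $(2,1)$. Each linear term has norm $\lesssim q/x$. Each quadratic term contains a factor $U_2^s$, so by (3.8) it also has norm $\lesssim q/x$. These three parts therefore change by $\lesssim q/x$. This proves (3.7) for $g,\nu_0,\nu_1$. It also proves (3.6), by Lemmas 3.3 and 3.4, because $\eta$ is small in terms of $L$.

It remains to estimate $\delta Z$. By homogeneity $D_0(y,y)$ is constant, so contracting $\int\varphi^4$ gives a multiple of $\int\varphi^2$. The linear term thus contributes to $Z$ only through $U_4^s-\operatorname{Loc}U_4^0$, whose norm is $\lesssim q/(\eta x)$. Together with (3.8), this gives
$$|\delta Z|_x\lesssim \frac{q}{\eta x^2}+\sup_s\|U_2^s\|^2\lesssim\frac{q}{\eta x^2}.\qquad∎$$

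The number $L$ will be fixed in the next proof. Given $\varepsilon$, define $\ell_j=L^{-j}\ell_0$ for $0\le j\le J$, with $\ell_0\in(1/L,1]$ and $\ell_J=\varepsilon$.

The renormalized parameters $r=\operatorname{Loc}V_{\ell_0}$ are a formal function of the bare interaction in $\mathfrak p$. The linear part of this function only adds multiples of $g$ to $\nu_0$ and $\nu_1$, so it is invertible. We may therefore express the Schwinger functions as formal series in $r\in\mathfrak p$. Let $\widehat S^\varepsilon_{k,n}(f;z,r)$ be the term of degree $n$.

**Proposition 3.6.** *For each $k$ and each compact $K\subset\Omega$ there is a constant $C$ such that, for all sufficiently small $\varepsilon$, all $n\ge1$ and all $z\in K$,*
$$|\widehat S^\varepsilon_{k,n}(f;z,r)|\le C^n\,n!\,|r|^n\prod_i\|f_i\|_{H^6}.$$

*Proof.* Take the bare interaction for which $\operatorname{Loc}V_{\ell_0}=\lambda r$. We proceed in four steps.

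**Step 1.** We let the weight $x$ increase with the scale index. With constants $b\geq1$ and $A\ge2b$ to be chosen, put
$$x_j=An+bj,\qquad Q=\max_{0\le j\le J}q_{\ell_j,x_j}(V_{\ell_j}).$$
The quadratic terms of $V_\ell$ have positive loop number. So do its nonlocal quartic terms, since the quartic term of order $\lambda$ is local. Thus $q_{\ell,x}(V_\ell)$ is a polynomial in $1/x$ of degree at most $n$, with nonnegative coefficients. It follows that
$$q_{\ell_i,x_j}(V_{\ell_i})\le Q\quad(i\le j),\qquad q_{\ell_{j+1},x_j}(V_{\ell_{j+1}})\le\Big(1+\frac b{An}\Big)^nQ\le2Q.\tag{3.9}$$

**Step 2.** Assume that $Q\le\eta/2$, $\eta\le1/c_L$ and $A\ge1/\eta$. By (3.6) and (3.9),
$$q_{\ell_j,x_j}\big((1-\operatorname{Loc})V_{\ell_j}\big)\le2cQ/L .$$
For $j=J$ the left side is zero.

We estimate the local part by starting from $\lambda r$ and summing (3.7) over the $j$ steps between $\ell_0$ and $\ell_j$, always with $x=x_j$. The first three terms in (3.5) contribute at most
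$$c|r|+c\,c_L\,jQ/x_j\le c|r|+c\,c_LQ/b .$$
The last term contributes at most
$$c|r|+c\,c_L\eta Q\sum_{i\le j}L^{-2(j-i)}.$$
Consequently
$$Q\le c|r|+c\big(L^{-1}+c_L/b+c_L\eta\big)Q .$$

**Step 3.** Choose first $L$, then $\eta$ and $b$, and finally $A$, so that the coefficient of $Q$ on the right is at most $1/2$. These choices do not depend on $n$ or $\varepsilon$. We have shown that $Q\le\eta/2$ implies $Q\le2c|r|$.

For fixed $n$ and $\varepsilon$, the quantity $Q$ is continuous in $r$ and vanishes at $r=0$. By continuity along rays,
$$Q\le2c|r|\qquad\text{whenever } |r|<\eta/(4c).$$

**Step 4.** Fix $j$ with $L^{2j}\ge\sup_K|z|$, and take $\varepsilon$ so small that $J\ge j$. Evaluating $V_{\ell_j}$ at $z\in K$ does not increase its norm. The remaining covariance satisfies $[C^{\ell_j}(z)]_{\ell_j}\le\gamma_K$, uniformly in $\varepsilon$.

Apply Lemma 3.4 to $V_\infty=\mathcal R_{C^{\ell_j}(z)}V_{\ell_j}(z)$. We take $x=A_Kn\geq x_j$ with $A_K$ large, and $|r|\le\delta_K$ with $\delta_K$ small. The $k$-leg coefficient of $\lambda^n$ in $V_\infty$ then has norm at most $2^k(A_Kn)^n$.

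Finally, $\|C^\varepsilon(z)f\|_{C^3}\le C_K\|f\|_{H^6}$. Formula (3.3) and homogeneity in $r$ give the result. ∎

### 3.4 Divergence of the Schwinger functions

**Theorem 3.7.** *Let $X$ be a compact connected homogeneous Riemannian four-manifold.*

*(i) Gevrey prescriptions exist.*

*(ii) In a Gevrey prescription, every $S_k(f;z)$ with $z>0$ is Gevrey. If $k\geq2$ is even and all $\int_Xf_i$ are nonzero, then $S_k(f;z)$ diverges factorially for all $z>0$ outside a polar set.*

*(iii) For every prescription there is a polar set $E$ such that, for each $z\in(0,\infty)\setminus E$, some two- or four-point function diverges factorially.*

*Proof.* **Step 1.** For every $\varepsilon$, impose $\operatorname{Loc}V_{\ell_0}=\lambda\int\varphi^4/4!$. Proposition 3.6, Montel's theorem and a diagonal argument give a sequence $\varepsilon\to0$ along which all coefficients converge. The limits are Gevrey, which proves (i).

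**Step 2.** Consider any Gevrey prescription, with $z_1,z_2$ as in Definition 3.1. We show that the bounds at these two masses propagate to all of $\Omega$.

Choose smooth functions $\psi_a$ such that the linear forms $Z\mapsto\int Z(d\psi_a,d\psi_a)$ are coordinates on the invariant symmetric tensors. Put $f_a=(\Delta+z_1)\psi_a$. Let $O^\varepsilon(r)$ be the formal map whose components are
$$\widehat S_4^\varepsilon(1,1,1,1;z_1),\qquad \widehat S_2^\varepsilon(1,1;z_1),\qquad \widehat S_2^\varepsilon(1,1;z_2),\qquad \widehat S_2^\varepsilon(f_a,f_a;z_1),$$
with their values at $r=0$ subtracted. By Proposition 3.6 this family is uniformly Gevrey.

To first order in $r=(g,Z,\nu_0,\nu_1)$, the interaction $V_\infty$ is (3.1) plus a term $g\,\tau^\varepsilon(z)\int\varphi^2$. The same proposition, with $n=1$, shows that $\tau^\varepsilon(z_1)$ and $\tau^\varepsilon(z_2)$ are bounded. The components listed above therefore determine successively $g$, the pair $(\nu_0,\nu_1)$, and $Z$. Hence the linear part of $O^\varepsilon$ has a uniformly bounded inverse for small $\varepsilon$.

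By Lemma 1.1, the series $\widehat S_k^\varepsilon(f;z)\circ(O^\varepsilon)^{-1}$ are uniformly Gevrey for $z$ in a compact set $K\subset\Omega$. We recover $S_k^\varepsilon(f;z)$ by substituting the series $o^\varepsilon(\lambda)$ that the given prescription assigns to the listed components. By hypothesis, $o^\varepsilon$ converges coefficientwise to a Gevrey series. Only its first $n$ coefficients enter $S^\varepsilon_{k,n}$, so Lemma 1.1 gives
$$\limsup_{\varepsilon\to0}\ \sup_{z\in K}|S^\varepsilon_{k,n}(f;z)|\le C_K^n\,n!.\tag{3.10}$$
The domain $\Omega$ is connected, and the coefficients converge on $(0,\infty)$. By Vitali's theorem they converge locally uniformly on $\Omega$, and the limits satisfy (3.10).

**Step 3.** A graph of order $\lambda^n$ with $k$ external legs has at most
$$d_n=2n+k/2$$
propagators. Equality requires $n$ quartic vertices, each carrying the coefficient $\lambda/4!$. Thus no counterterm occurs in a graph with $d_n$ propagators.

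The kernel $C^\varepsilon(z)$ has simple poles, and its residue at $z=0$ is the constant $|X|^{-1}$, where $|X|$ is the volume. All poles of $S^\varepsilon_{k,n}$ therefore have order at most $d_n$, and
$$\lim_{z\to0}z^{d_n}S^\varepsilon_{k,n}(f;z)=\frac{(-1)^n\,N_{n,k}}{n!\,(4!)^n\,|X|^{n+k/2}}\prod_i\int_Xf_i .\tag{3.11}$$
Here $N_{n,k}$ counts the connected pairings of $k$ external legs and the legs of $n$ labelled quartic vertices. The right side does not depend on $\varepsilon$. By Cauchy's formula, both (3.11) and the bound on the pole orders hold for the limit $S_{k,n}$.

To bound $N_{n,k}$ from below, order the vertices in any of $n!$ ways. Use their first two legs to form a chain from the first external leg to the second. Attach the other external legs to fixed unused legs, and pair the rest arbitrarily. These pairings are distinct and connected, so for large $n$
$$N_{n,k}\ge n!\,(2n-k+1)!!\ .$$
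The modulus of (3.11) is thus at least $c_1^nn!$ for large $n$, with $c_1>0$.

**Step 4.** Let $\Pi$ be an entire function with simple zeros exactly on $-\operatorname{spec}\Delta$. The functions
$$F_n(z)=\Pi(z)^{d_n}S_{k,n}(f;z)/n!$$
are entire. By (3.10) and the maximum principle they are bounded by $C_R^n$ on each disc. By Step 3, $|F_n(0)|\ge c_2^n>0$ for large $n$. Lemma 1.3 now proves (ii).

For a Gevrey prescription, (iii) follows from (ii). In any other prescription there is at most one $z>0$ at which all two- and four-point functions are Gevrey. A series that is not Gevrey diverges factorially, so (iii) holds in this case as well. ∎

## 4. Large orders in quantum field theory: the effective potential

On $\mathbb R^4$ the Laplacian has no isolated eigenvalue. A constant field provides another parameter, in which the coefficients are polynomials. Their leading terms belong to a cubic theory, where we can control the signs.

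### 4.1 Mass independent schemes

Consider the potential $\frac12m^2\varphi^2+\frac{\lambda}{4!}\varphi^4$. Fix $\lambda>0$ and a renormalization scale $\mu$. For a constant field $v$ with $M^2=m^2+\lambda v^2/2>0$, put
$$t=\lambda v^2/M^2,\qquad s=\log(\mu^2/M^2),\qquad u=\hbar\lambda .$$

We use the standard description of the effective potential $U$ in the $\overline{\mathrm{MS}}$ scheme [26, 27]. For $l\ge2$, its $l$-loop term is minus the sum of the renormalized one-particle irreducible vacuum graphs. The propagator is $(p^2+M^2)^{-1}$, the cubic vertex is $-\lambda v$, and the quartic vertex is $-\lambda$. The amplitude of a graph with $V_3$ cubic vertices is $M^{4-V_3}$ times a polynomial in $s$ of degree at most $l$. Minimal subtraction commutes with $\partial/\partial M^2$.

Including the classical and one-loop terms, we obtain
$$U=\frac{M^4}{\lambda}\sum_{l\ge0}u^lP_l(t,s).\tag{4.1}$$
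Here $P_0$ is quadratic in $t$. For $l\ge1$, the polynomial $P_l$ has degree at most $l-1$ in $t$ and at most $l$ in $s$.

**Definition 4.1.** A *mass independent scheme* is obtained from (4.1) by the substitutions
$$\lambda\mapsto\lambda\,a(u),\qquad m^2\mapsto m^2b(u),\qquad v^2\mapsto v^2c(u),$$
followed by the addition of $m^4d(u)/\lambda$. The series $a,b,c\in1+u\mathbb R[[u]]$ and $d\in u\mathbb R[[u]]$ are arbitrary.

These are the finite renormalizations of the coupling, the mass, the field strength and the vacuum energy that are compatible with the scaling axiom of [1, 3].

The substitutions multiply $M^2$ by
$$\rho=b+\tfrac12(ac-b)t=1+u\alpha(u)+ut\,\beta(u),$$
for suitable series $\alpha,\beta$. They send $(t,s)$ to $(act/\rho,\ s-\log\rho)$. Each term of (4.1) with $l\ge1$ therefore becomes $uM^4/\lambda$ times a power series in $u$ and $w=ut$.

Thus (4.1) holds in the new scheme, with polynomials $\widetilde P_l$ of degree $O(l)$. For $N\ge3$, let $-E_N(s)$ be the coefficient of $t^N$ in $\widetilde P_{N+1}$. To compute it, we set $u=0$ at fixed $w$ in the power series just described. The classical term and the term containing $d$ do not contribute, since they have degree two in $t$.

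In units $M=1$, the result is as follows. The number $E_N(s)$ is the coefficient of $w^N$ in the sum of the bridgeless connected vacuum graphs with:

- propagator $C(p)=(1+p^2)^{-1}$;
- cubic vertices of weight $w^{1/2}$;
- bivalent vertices of weight $-\beta(0)w$.

Only the constant $\beta(0)$ remains of the scheme.

### 4.2 Divergence of the effective potential

**Proposition 4.2.** *For all sufficiently large real $s$, the series $\sum_{N\geq3}E_N(s)w^N$ diverges factorially.*

*Proof.* **Step 1.** A subgraph with $V_3$ cubic vertices, $V_2$ bivalent vertices and $e$ external legs has degree of divergence $4-V_3-2V_2-e$. For $N\ge3$, the only divergent irreducible subgraphs are therefore double edges, which we call bubbles. They are pairwise disjoint. Once they are subtracted, the integrals converge absolutely by Weinberg's power counting theorem [28].

A subtracted bubble and a bivalent vertex add up to $w\sigma(p)$, where
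$$\sigma(p)=\frac1{32\pi^2}\Big(s'-\int_0^1\log\big(1+\theta(1-\theta)p^2\big)d\theta\Big),\qquad s'=s-32\pi^2\beta(0).$$
The integral is at most $\log(1+p^2)$. For real $s$, the function $F=C\sigma$ therefore satisfies
$$F(p)\ge-\delta,\qquad \delta=e^{-s'}.\tag{4.2}$$

**Step 2.** Erase all bivalent vertices, and repeatedly replace a bubble and its adjacent edges by a single edge. This is the usual reduction of a graph to its core by removal of melons; compare [29]. The result does not depend on the order of the operations. It is either a circle or a simple bridgeless cubic graph.

The sum over graphs with a given cubic core is obtained by placing on each edge the dressed propagator $D=C(1+H)$ determined by
$$H=wC\,(1+H)\Big(\sigma+C*(CH)+\tfrac12(CH)*(CH)\Big).\tag{4.3}$$
The convolution includes the factor $(2\pi)^{-4}$.

We solve (4.3) in the Banach space with norm $\sup\langle p\rangle^{3/2}|H(p)|$. In four dimensions,
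$$\langle p\rangle^{-2}*\langle p\rangle^{-7/2}=O(\langle p\rangle^{-3/2}).$$
The implicit function theorem therefore gives a solution that is analytic near $w=0$, uniformly for $s$ in compact subsets of $\mathbb C$. Substituting it back into (4.3) yields
$$H=wF+O\big(w^2\langle p\rangle^{-3}\big).\tag{4.4}$$

**Step 3.** Two cores need separate treatment: the circle and the tetrahedron. We show that each contributes at most $K^N$, where $K$ denotes constants that may depend on $s$.

For the tetrahedron and $N\ge3$, at least one edge carries a factor $H$. Its decay removes the overall logarithmic divergence. Analyticity in $w$ then gives the bound.

The contribution of the circle has the form $(M^2)^{2-N}q_N(s)$, with $\deg q_N\le N$. Applying $-\partial/\partial M^2$ marks an edge, and cutting the marked edge produces the graphs of $D$. Hence
$$(N-2)q_N+q_N'=\frac12\,[w^N]\int D(p)\frac{d^4p}{(2\pi)^4}.$$
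By (4.4), the right side is bounded by $K^N$ for $|s|\le1$, and so are its coefficients as a polynomial in $s$. The operator $N-2+\partial_s$ has the inverse
$$\sum_{i\le N}(-1)^i(N-2)^{-i-1}\partial_s^i$$
on these polynomials. This gives the same type of bound for $q_N$.

**Step 4.** For $N\ge3$, let $a_N$ be the sum of the simple bridgeless connected cubic graphs with $2N$ vertices, with propagator $C$ and weight $1/|\mathrm{Aut}|$. Each amplitude is finite, positive and independent of $s$.

In position space, restrict all vertices to a unit ball around one fixed vertex. This bounds each amplitude below by $c_1^N$, with $c_1>0$.

To count graphs, start from a cycle on $1,\dots,2N$ and match its first half with its second half, joining $1$ to $N+1$ and $N$ to $2N$. This gives $(N-2)!$ graphs of the required kind. An isomorphism class occurs at most $2N\,3^{2N}/|\mathrm{Aut}|$ times, since the numerator bounds the number of its labelled Hamiltonian cycles. Hence there is $\kappa>0$, independent of $s$, such that
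$$a_N\ge(2\kappa)^NN!\qquad\text{for large }N.$$

The sequence $a_N/(\kappa^NN!)$ is unbounded, so it exceeds all its previous values for infinitely many $N$. For these $N$ and $0\le j\le N-3$,
$$a_{N-j}\le a_N\,\kappa^{-j}\frac{(N-j)!}{N!}\le a_N\Big(\frac{e}{\kappa N}\Big)^j.\tag{4.5}$$

**Step 5.** On a core with at most $3N$ edges, write
$$\prod_{\text{edges}}(1+H)=\exp\big(wY+R(w)\big),\qquad Y=\sum_{\text{edges}}F .$$
By (4.2) and Step 2, $-3N\delta\le Y$ and $|Y|\le3NK$. The series $R$ is dominated coefficientwise by
$$\overline R(w)=3N\sum_{j\ge2}(Kw)^j .$$
All these bounds are uniform in the momenta. For $j\ge1$, the coefficient of $w^j$ in the product is therefore at least
$$-\frac{(3N\delta)^j}{j!}-[w^j]\,e^{3NKw}\big(e^{\overline R(w)}-1\big).$$

Integrate this against the positive momentum space integrands of the cores of order $N-j$, and sum over $j$ using (4.5). At $w=e/(\kappa N)$ we have $\overline R(w)=O(1/N)$. Along the sequence of Step 4 we obtain
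$$E_N(s)\ge a_N\big(2-e^{3e\delta/\kappa}-O(1/N)\big)-K^N .$$
For large $s$ we have $3e\delta/\kappa\le1/2$. Then $E_N(s)\ge a_N/4$ for infinitely many $N$. ∎

**Theorem 4.3.** *Fix $\lambda,\mu>0$ and any mass independent scheme. For Lebesgue almost every $(m^2,v)$ with $m^2+\lambda v^2/2>0$, the loop expansion of the effective potential of the $\varphi^4$ theory on $\mathbb R^4$ diverges factorially.*

*Proof.* The map $(m^2,v)\mapsto(t,s)$ is a local diffeomorphism for $v\ne0$. If the statement failed, $(|\widetilde P_l(t,s)|/l!)^{1/l}$ would tend to zero on a set of positive measure. By Lemma 1.2, the same would hold uniformly for the coefficients of $\widetilde P_l/l!$. In particular, $(|E_N(s)|/N!)^{1/N}$ would tend to zero for every $s$, contradicting Proposition 4.2. ∎
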